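\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\makeatletter
\renewcommand{\paragraph}{\@startsection{paragraph}{4}%
  \z@{.5\linespacing\@plus.7\linespacing}{-\fontdimen2\font}%
  {\normalfont\bfseries}}
\makeatother
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\load}{\operatorname{load}}

\title[Separators in linear work]{Planar and minor-free separators in
linear work and polylogarithmic depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In a planar graph on $n$ vertices, and more generally in a graph excluding any
fixed minor, a balanced separator of size $O(\sqrt n)$ and an $r$-division for
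any prescribed $r$ can be found deterministically with $O(n)$ work and
polylogarithmic depth.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A \emph{balanced separator} of an $n$-vertex graph is a set of vertices whose
removal leaves no component with more than $2n/3$ vertices. An
\emph{$r$-division} is a partition of the edges into $O(n/r)$ regions, each of
which has $O(r)$ vertices and shares only $O(\sqrt r)$ of them with other
regions. Lipton and Tarjan \cite{LT79} proved that planar graphs have balanced
separators of size $O(\sqrt n)$ and found them in linear time. Alon, Seymour,
and Thomas \cite{AST90} extended the size bound to graphs excluding a fixed
minor, and Frederickson \cite{Fre87} obtained $r$-divisions by separating
recursively. These structures underlie most divide-and-conquer algorithms on
such graphs, and their parallel construction has been studied since the 1980s.

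We measure a parallel algorithm by its \emph{work}, the number of operations it
executes, and its \emph{depth}, the number of parallel steps it needs
\cite{JaJ92}. Graphs excluding a fixed minor have $O(n)$ edges, so the goal is
$O(n)$ work and $\poly(\log n)$ depth. The obstacle is that the Lipton--Tarjan
algorithm begins with a breadth-first search, and the known polylogarithmic-depth
substitutes for that search take superlinear work.

\paragraph{State of the Art.}
For planar graphs, Miller \cite{Mil86} obtained polylogarithmic depth with
polynomial work. Gazit and Miller \cite{GM87} gave a randomized algorithm with
$O(n^{1+\varepsilon})$ work, and Klein \cite{Kle93} lowered the work to
$n\poly(\log n)$ by random sampling. Linear work has been reached only with
concessions. The parallel construction of Goodrich \cite{Goo95} takes a
breadth-first search tree as input and yields separators of size
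$O(n^{1/2+\varepsilon})$. Koutis and Miller \cite{KM07} split an embedded planar
graph into pieces of size $O(r)$ with total boundary $O(n/\sqrt r)$ in linear
work, but their depth is $O(r\log n)$, which is polylogarithmic only for small
pieces.

For graphs excluding a fixed minor, even the sequential problem stayed open
until recently. The algorithm of \cite{AST90} takes $O(n^{3/2})$ time. Reed and
Wood \cite{RW09} achieved linear time with separators of size $O(n^{2/3})$, and
Kawarabayashi and Reed \cite{KR10} achieved size $O(\sqrt n)$ in time
$O(n^{1+\varepsilon})$. Bonnet, Korhonen, Le, Li, and Masa\v{r}\'ik
\cite{BKLLM25} then obtained size $O(\sqrt n)$ in linear time, using a sequence
of vertex-weighted breadth-first searches. Applying their algorithm recursively
gives $r$-divisions in $O(n\log n)$ time, whereas linear time is known for planar
graphs \cite{Goo95,KMS13}.

\paragraph{Our Contributions.}
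We obtain separators of size $O(\sqrt n)$ with linear work and polylogarithmic
depth, without randomness and without an embedding.

\begin{theorem}[cf.\ Corollary~\ref{cor:separator}]\label{thm:intro-sep}
For every fixed $h$, a balanced separator of size $O(\sqrt n)$ in a
$K_h$-minor-free graph can be found deterministically with $O(n)$ work and
$\poly(\log n)$ depth.
\end{theorem}

\begin{theorem}[cf.\ Corollary~\ref{cor:regions}]\label{thm:intro-div}
For every fixed $h$, given a $K_h$-minor-free graph and any $1\le r\le n$, an
$r$-division can be found deterministically with $O(n)$ work and
$\poly(\log n)$ depth.
\end{theorem}

To our knowledge, both theorems are new already for planar graphs, even among
randomized algorithms, and Theorem~\ref{thm:intro-div} is also the first
sequential linear-time construction of $r$-divisions for all $r$ in minor-free
graphs. We do not optimize the dependence on $h$ or the exponent in the depth.

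The proof compresses the graph by a polylogarithmic factor and then applies an
algorithm with polylogarithmic overhead. An arbitrary compression would inflate
the separator. We therefore give each contracted vertex $v$ a \emph{cost} $c(v)$,
which bounds the number of original vertices needed to cut it off, and keep
$\sum_v c(v)^2=O(n)$. Theorem~\ref{thm:costs} finds a separator of cost
$O\big((\sum_v c(v)^2)^{1/2}\big)$ in near-linear work. Bounds of this form are
known for planar graphs \cite{Dji00}. Our proof adapts the reweighting scheme of
\cite{BKLLM25} and the decomposition of Klein, Plotkin, and Rao \cite{KPR93} to
vertex costs and approximate distances.

Contracting the pieces of an $r$-division shrinks the graph by a factor of about
$\sqrt r$ and increases the sum of squared costs by only a constant factor. To
obtain such a division we first cut the graph crudely into small parts, so that
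the overhead of the near-linear algorithm depends on $r$ and not on $n$. Two
compressions then suffice. The first has $r=\poly(\log\log n)$ and is done by
table lookup. It pays for the second, which has $r=\poly(\log n)$ and pays for
the global computation.

\paragraph{Paper Organization.}
Section~\ref{sec:prelims} collects the results that we use.
Section~\ref{sec:costs} gives the near-linear algorithm with costs.
Section~\ref{sec:divisions} shows how to create, refine, and contract divisions,
and Section~\ref{sec:linear} combines these steps.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Model of computation.}
All algorithms are deterministic and run on a CREW PRAM with
$\Theta(\log n)$-bit words and unit-cost arithmetic and bitwise operations. We
fix $h\ge 3$, and all hidden constants may depend on $h$. The input is a simple
graph $G$ on $n$ vertices, given by adjacency arrays and promised to be
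$K_h$-minor-free. For a function $f$ on vertices, $f(X)$ means
$\sum_{v\in X}f(v)$, and $\langle f,g\rangle$ means $\sum_v f(v)g(v)$.

\paragraph{Basic subroutines.}
Prefix sums and filtering take linear work and logarithmic depth. Sorting,
connected components, spanning trees, and subtree sums on inputs of size $N$
take $N\poly(\log N)$ work and $\poly(\log N)$ depth, and for sorting the work is
$O(N\log N)$ \cite{JaJ92}. A single processor can sort $k\le\poly(\log n)$ keys
of $O(1)$ words each in $O(k)$ time, using the dynamic fusion nodes of
\cite{PT14}. We need two further results.

\begin{theorem}[Rozho\v{n}, Grunau, Haeupler, Zuzic, and Li \cite{RGHZL22}]
\label{thm:sssp}
Given a connected undirected graph with at most $N$ edges and positive integer
lengths at most $\poly(N)$, a source, and $\varepsilon\in(0,1]$, one can compute
a spanning tree that preserves all distances from the source up to a factor
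$1+\varepsilon$, in $N\poly(\varepsilon^{-1}\log N)$ work and
$\poly(\varepsilon^{-1}\log N)$ depth.
\end{theorem}

\begin{theorem}[Hutton and Melrod {\cite[Theorem 3.1, Remark 3.2]{HM26}}, after
\cite{Lub93,Han95}]\label{thm:bits}
Given a sum of $O(N)$ functions, each depending on at most two of $N$ bits and
computable in constant time, one can find an assignment whose value is at least
the mean over uniformly random assignments, in $O(N)$ work and $O(\log^2N)$
depth.
\end{theorem}

\paragraph{Minor-free graphs.}
There is an integer $d=d(h)$ such that every $K_h$-minor-free graph is
$d$-degenerate \cite{Mad67}. Such a graph therefore has an orientation with
out-degrees at most $d$, and at most $d$ times as many edges as vertices.

We may assume that the two array entries of each edge point to each other.
Indeed, at least half of the vertices have degree at most $4d$, and an entry
naming such a vertex finds its partner in constant time. Deleting these vertices
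and repeating takes $O(n)$ work and $O(\log^2 n)$ depth in total. The following
fact is standard.

\begin{lemma}\label{lem:nbhd}
In a $K_h$-minor-free bipartite graph with sides $X$ and $Y$, the vertices of
$X$ have at most $(d+2^d)|Y|$ distinct nonempty neighborhoods.
\end{lemma}
\begin{proof}
Start with the empty graph $F$ on $Y$ and scan $X$. Whenever $x$ has two
neighbors that are nonadjacent in $F$, add the edge between one such pair. The
final graph $F$ is a minor of the given graph, so at most $d|Y|$ vertices add an
edge. The neighborhood of every other vertex is a clique of $F$, and a
$d$-degenerate graph on $Y$ has at most $2^d|Y|$ nonempty cliques.
\end{proof}

\section{Separators with vertex costs}\label{sec:costs}

This section proves the near-linear result that we will apply to compressed
graphs and to small pieces. It is important that its overhead depends only on
the size of its own input.

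\begin{theorem}\label{thm:costs}
Let $H=(V,E)$ be a $K_h$-minor-free graph on $N$ vertices, with positive integer
costs $c$ and nonnegative integer weights $\mu$, all at most $\poly(n)$. In
$N\poly(\log N)$ work and $\poly(\log N)$ depth one can find $S\subseteq V$ with
\[
  c(S)=O\big(\sqrt{\langle c,c\rangle}\,\big)
\]
such that every component of $H-S$ has weight at most $\frac23\mu(V)$.
\end{theorem}

We first normalize. Choose an integer $\lambda$ between
$\sqrt{\langle c,c\rangle/N}$ and twice that number, and put
$c':=\lceil c/\lambda\rceil$. Then $\langle c',c'\rangle\le 4N$ and
$c\le\lambda c'$. We may therefore assume that $\langle c,c\rangle\le4N$ and aim
for $c(S)=O(\sqrt N)$. The case $\mu(V)=0$ is trivial, so we also scale $\mu$ to
a probability measure. A set is \emph{heavy} if its weight exceeds $2/3$.

\subsection{Potentials}
Consider a connected graph with edge lengths $w$ and a root $z$. A
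\emph{potential} is a function $\varphi\ge0$ on its vertices with $\varphi(z)=0$
such that
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $|\varphi(u)-\varphi(v)|\le 3w(uv)$ for every edge $uv$;
\item\label{P2} every $v\ne z$ has a neighbor $p$, called its parent, with
$\varphi(p)\le\varphi(v)-w(pv)$.
\end{enumerate}
Following parents from any vertex gives its \emph{descending path}, which ends
at $z$. The length of any part of this path is at most the drop of $\varphi$
along that part. The next lemma is a form of the smoothing theorem of
\cite{RHMGZ23}, and we include a proof along their lines.

\begin{lemma}\label{lem:potential}
If the graph has $O(N)$ edges and positive integer lengths at most $\poly(N)$,
a potential can be computed in $N\poly(\log N)$ work and $\poly(\log N)$ depth.
\end{lemma}
\begin{proof}
Choose a positive integer $T=O(\log N)$ such that $2^T$ is at least the total
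edge length, and put $\delta_i:=T2^{T-i}$. We maintain an integer function
$\psi\ge0$ with $\psi(z)=0$ such that $\psi/T$ satisfies \ref{P2} and, after $i$
rounds,
\begin{equation}\label{eq:smooth}
  \psi(v)-\psi(u)\le (T+i)\dist(u,v)+\delta_i\qquad\text{for all }u,v.
\end{equation}
Initially $\psi$ is $T$ times the distance from $z$ in any spanning tree. After
$T$ rounds, $\psi/T$ also satisfies \ref{P1}, since $\delta_T=T$ and $w\ge1$.

To describe a round, write $\alpha=T+i$, $\delta=\delta_i$, and
$\omega=(\alpha+1)\delta$. We approximate the function
\[
  \psi^*(v):=\min_u\big\{\psi(u)+(\alpha+1)\dist(u,v)\big\}.
\]
If $u$ attains the minimum, then
$(\alpha+1)\dist(u,v)\le\psi(v)-\psi(u)$, so \eqref{eq:smooth} gives
$\dist(u,v)\le\delta$. By \eqref{eq:smooth} again, $\psi$ varies by at most
$\omega$ on a shortest $u$--$v$ path. This path therefore lies in one of the
windows $V_j:=\{x:j\omega\le\psi(x)<(j+2)\omega\}$.

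Take the disjoint union of the subgraphs induced by the nonempty windows, with
lengths multiplied by $\alpha+1$. Each vertex has at most two copies. Join a new
source to the copy of $x$ in $V_j$ by an edge of length $\psi(x)-j\omega+1$. All
distances from the source are at most $2\omega$, so Theorem~\ref{thm:sssp} with
$\varepsilon=1/(4\alpha+4)$ gives a tree with additive error at most $\delta/2$.
Give each copy in $V_j$ the value $j\omega-1$ plus its tree distance from the
source. Let $\psi'(v)$ be the minimum of $\psi(v)$ and the values of the copies
of $v$.

The value of a copy of $v$ equals $\psi(u)$ plus $\alpha+1$ times the length of
some $u$--$v$ path. Together with the preceding observations, this gives
$\psi^*\le\psi'\le\psi^*+\delta/2$. Since
$\psi^*(v)-\psi^*(u)\le(\alpha+1)\dist(u,v)$, the function $\psi'$ satisfies
\eqref{eq:smooth} for $i+1$.

It remains to check \ref{P2} at a vertex $v\ne z$. If $\psi'(v)=\psi(v)$, the old
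parent still works because $\psi'\le\psi$. Otherwise $\psi'(v)$ is the value of a
copy whose tree parent is not the source. That parent is a copy of a neighbor
$p$, and $\psi'(p)\le\psi'(v)-Tw(pv)$.
\end{proof}

\subsection{Chopping}
Given integer vertex lengths $1\le\ell\le\poly(N)$ on $H$, give each edge $uv$
the length $\ell(u)+\ell(v)$. The following is the argument of Klein, Plotkin,
and Rao \cite{KPR93}, with potentials in place of distances.

\begin{lemma}\label{lem:chop}
Given $\ell$ and an integer $1\le\Delta\le N$, one can compute, in
$N\poly(\log N)$ work and $\poly(\log N)$ depth, either
\begin{enumerate}[label=(\alph*)]
\item\label{out:sep} a set $S$ with $c(S)\le(7h+2)\langle c,\ell\rangle/\Delta$
such that $H-S$ has no heavy component, or
\item\label{out:core} a heavy connected set $K$ on which $\ell\le\Delta/2$, any
two of whose vertices are at distance at most $23h^2\Delta$ in $H$.
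\end{enumerate}
\end{lemma}
\begin{proof}
Let $S_0:=\{v:\ell(v)>\Delta/2\}$, so that
$c(S_0)\le2\langle c,\ell\rangle/\Delta$. If $H-S_0$ has no heavy component,
return $S_0$. Otherwise let $G_1$ be that component. Its edges have length at
most $\Delta$.

For $i=1,\dots,h$, compute a potential $\varphi_i$ on $G_i$ with any root. For an
offset $\theta\in\{0,\dots,\Delta-1\}$, let $S_i$ consist of the vertices $v$ of
$G_i$ for which the interval
\[
  [\varphi_i(v)-3\ell(v),\ \varphi_i(v)+3\ell(v)]
\]
meets $\theta+\Delta\mathbf Z$. A vertex $v$ belongs to $S_i$ for a cyclic
interval of at most $7\ell(v)$ offsets. By sorting and prefix sums we find an
offset with $c(S_i)\le7\langle c,\ell\rangle/\Delta$.

Partition $G_i$ into \emph{slabs} according to
$\lfloor(\varphi_i-\theta)/\Delta\rfloor$. By \ref{P1}, adjacent vertices have
intersecting intervals, so every edge between different slabs has an endpoint in
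$S_i$. If the subgraph induced by some slab has a heavy component, call it
$G_{i+1}$. Here the vertices of $S_i$ are not deleted. If there is no such
component, return $S:=S_0\cup\dots\cup S_i$. This is outcome \ref{out:sep}: a
heavy component of $H-S$ would lie successively in $G_1,\dots,G_i$, and then in a
single slab of $G_i$.

If $G_{h+1}$ exists, return its vertex set as $K$. Suppose that $x,y\in K$ have
distance greater than $23h^2\Delta$ in $H$. Along an $x$--$y$ path in $G_{h+1}$,
let $t_j$ be the first vertex at distance at least $23hj\Delta$ from $x$, for
$j=1,\dots,h$. Since edges of the path have length at most $\Delta$, the vertices
$t_j$ have pairwise distances greater than $22h\Delta$. We use them to construct
a $K_{h,h}$ minor. This is a contradiction, because $K_{h,h}$ has a $K_h$ minor.

Let $[a_i,a_i+\Delta)$ be the range of $\varphi_i$ that defines the slab
containing $G_{i+1}$, and put
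\[
  Z_i:=\{v\in V(G_i):\varphi_i(v)<a_i-10\Delta\}.
\]
These sets are pairwise disjoint, since
$Z_i\subseteq V(G_i)\setminus V(G_{i+1})$. Set $t_j^{h+1}:=t_j$. For
$i=h,\dots,1$, let $P_j^i$ be the part outside $Z_i$ of the descending path of
$t_j^{i+1}$ for $\varphi_i$. Its length is less than $11\Delta$, and $t_j^i$ will
be one of its vertices. Inductively, then, $P_j^i$ stays within distance
$11h\Delta$ of $t_j$. In particular $P_1^i$ and $P_2^i$ cannot both reach the
root, so the root lies in $Z_i$. Thus $Z_i$ is nonempty, is connected by
\ref{P2}, and is adjacent to the end of every $P_j^i$. Let $t_j^i$ be the first
vertex of the descending path with $\varphi_i<a_i-4\Delta$. The potential drops
by at most $3\Delta$ per edge, so
\begin{equation}\label{eq:tail}
  a_i-7\Delta\le\varphi_i(t_j^i)<a_i-4\Delta,
\end{equation}
and $t_j^i$ does lie on $P_j^i$.

The sets $A_j:=\bigcup_iV(P_j^i)$ are connected, pairwise disjoint, and adjacent
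to every $Z_i$. It remains to show that $P_j^i$ avoids every $Z_k$. For $k=i$
this holds by definition, and for $k<i$ it holds because $P_j^i$ lies in
$G_i\subseteq G_{k+1}$. Let $k>i$, so that $Z_k\subseteq V(G_{i+1})$. The
vertices of $P_j^i$ with $\varphi_i\ge a_i$ form an initial segment of length
less than $\Delta$. This segment lies in $G_{i+1}$, which is a component of its
slab, and the rest of the path lies outside $G_{i+1}$. By \ref{P1} and
\eqref{eq:tail} for $i+1$, the values of $\varphi_{i+1}$ on the segment lie
strictly between $a_{i+1}-10\Delta$ and $a_{i+1}$. Hence the segment avoids both
$Z_{i+1}$ and $G_{i+2}$, and therefore avoids $Z_k$.
\end{proof}

\subsection{Reweighting}
As in \cite{BKLLM25}, whenever outcome \ref{out:core} occurs we lengthen the
vertices that are heavily used by a tree of short paths, and try again.

\begin{proof}[Proof of Theorem~\ref{thm:costs}]
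Put $q:=\lceil\sqrt N\rceil$, $\Delta:=\lfloor q/(500h^5)\rfloor$, and
$R:=46h^2\Delta$. If $\Delta=0$, then $N=O(1)$ and we return $V$. Otherwise
$\Delta=\Theta(\sqrt N)$. For $j=1,\dots,h$, apply Lemma~\ref{lem:chop} with
\[
  \ell_j(v):=c(v)+\Big\lfloor q\sum_{i<j}f_i(v)\Big\rfloor,
\]
where the functions $f_i\colon V\to[0,1]$ come from earlier rounds. In outcome
\ref{out:sep}, return the separator. In outcome \ref{out:core} we obtain a set
$K_j$. Choose $z_j\in K_j$ and apply Theorem~\ref{thm:sssp}, with
$\varepsilon=1$, to the component of $H$ containing it. Let $P_j(x)$ be the tree
path from $z_j$ to $x$, and compute by subtree sums
\[
  f_j(v):=\mu\{x\in K_j: v\in P_j(x)\}.
\]
For $x\in K_j$, the vertices of $P_j(x)$ have total length at most $R$. Hence
$\langle\ell_j,f_j\rangle\le R$. Since $\ell_j\ge c$ and, because $c\ge1$, also
$\ell_j\ge q\sum_{i<j}f_i$, we obtain
\begin{equation}\label{eq:overlap}
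  \langle c,f_j\rangle\le R
  \qquad\text{and}\qquad
  \sum_{i<j}\langle f_i,f_j\rangle\le R/q .
\end{equation}
The first inequality gives $\langle c,\ell_j\rangle\le4N+hqR=O(N)$ in every
round. Any separator that we return therefore has cost $O(\sqrt N)$. The work and
depth bounds follow because there are at most $h$ rounds.

Suppose that all $h$ rounds end in outcome \ref{out:core}. Every set
$K_i\cap K_j$ has weight more than $1/3$. Independently for each unordered pair
$\{i,j\}$, draw $x_{ij}=x_{ji}$ from $\mu$ conditioned on this set, and write
$P_{ij}:=P_i(x_{ij})$. A vertex $v$ lies on $P_{ij}$ with probability at most
$3f_i(v)$. If $i<j$ and $\{i,k\}\ne\{j,l\}$, the paths $P_{ik}$ and $P_{jl}$ are
independent, so they intersect with probability at most
$9\langle f_i,f_j\rangle$. By \eqref{eq:overlap}, these probabilities sum to at
most
\[
  9h^3R/q=414h^5\Delta/q<1.
\]
Fix an outcome with no such intersection. Two paths with different first indices
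now meet only if they are $P_{ij}$ and $P_{ji}$.

For $i<j$, the root $z_j$ is not on $P_{ij}$, since it lies on $P_{jl}$ for an
index $l\notin\{i,j\}$. Shorten $P_{ji}$ so that it ends just before its first
vertex on $P_{ij}$. The $h$ sets $\bigcup_{l\ne j}V(P_{jl})$ are then connected,
disjoint, and pairwise adjacent. They form a $K_h$ minor, a contradiction.
\end{proof}

\section{Divisions}\label{sec:divisions}

An \emph{instance} is a $K_h$-minor-free graph $H$ with positive integer costs
$c$ and \emph{masses} $m$ satisfying $c(v)^2\le m(v)$. We write $N$ for its
number of vertices and $M$ for its total mass, so $N\le M$. All our instances
will have $M=O(n)$. The input graph is an instance with $c=m=1$.

It is convenient to describe divisions by vertices. A \emph{division} consists of
a \emph{boundary} $B\subseteq V(H)$ and a partition of $V(H)\setminus B$ into
\emph{cells}, with no edge between different cells. Cells need not be connected,
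and each is stored as an array. Let $\partial C\subseteq B$ be the set of
neighbors of a cell $C$, and let $H\langle C\rangle$ be the graph on
$C\cup\partial C$ formed by the edges incident to $C$. The \emph{size} of $C$ is
the number of vertices and edges of $H\langle C\rangle$. The sizes of all cells
sum to $O(N)$. The \emph{total cost} of the division is
$c(B)+\sum_Cc(\partial C)$. The division has \emph{scale $r$} if its total cost
is $O(M/\sqrt r)$ and every cell satisfies
\[
  m(C)=O(r)\qquad\text{and}\qquad c(\partial C)=O(\sqrt r).
\]
We compose the lemmas below only a bounded number of times, so the hidden
constants continue to depend only on $h$.

\subsection{Creating small cells}
The first lemma gives a crude division and ignores costs and masses. Its first
step is the heavy-edge contraction of \cite{CHW08}, modified to control cluster
sizes and work. Its second step groups clusters with equal neighborhoods, as is
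done in \cite{MZ08,RW09}. To avoid a global sort, we look for them only within
short blocks of adjacency arrays, an idea of Bodlaender and Hagerup \cite{BH98}.

\begin{lemma}\label{lem:crude}
For an integer $2\le L\le n$, one can compute a division with
$|B|+\sum_C|\partial C|=O(N/L)$ whose cells have size at most
$s=2^{O(\log^2L)}$. The algorithm sorts lists of length at most $s$ and total
length $O(N)$, in $O(\log L)$ parallel batches. Apart from this it takes $O(N)$
work and $\poly(\log n)$ depth.
\end{lemma}
\begin{proof}
\emph{Forming clusters.} Put the $O(N/L^2)$ vertices of degree greater than $L^2$
into a set $B_0$. We maintain a partition of $V(H)\setminus B_0$ into connected
\emph{clusters}, initially singletons. After $t$ rounds, every cluster will have
at most $L^{3t}$ vertices. Let $J$ be the simple graph obtained from $H-B_0$ by
contracting the clusters, with isolated clusters set aside. The
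\emph{multiplicity} of an edge of $J$ is the number of edges of $H$ that it
represents. Its \emph{value} is its multiplicity in odd rounds and $1$ in even
rounds.

In round $t$, every vertex of $J$ points along an incident edge of maximum value.
Since $J$ has an orientation with out-degrees at most $d$, the values of the
pointers sum to at least $1/d$ of the total value of $J$. By
Theorem~\ref{thm:bits}, we can assign bits to the vertices of $J$ so that the
pointers leading from a $0$ to a $1$ carry at least a quarter of this sum. These
pointers use distinct edges and form disjoint stars whose centers have bit $1$.

If the clusters of a star contain at most $L^{3t}$ vertices in total, merge them.
Otherwise move the vertices of its center into $B_0$ and leave its other clusters
unchanged. In the latter case the center holds at most an $L^{-3}$ fraction of
the star's vertices, so $B_0$ gains at most $N/L^3$ vertices per round. In both
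cases the edges of the star disappear from $J$.

Neither the number of edges of $J$ nor their total multiplicity ever increases,
and every two rounds multiply each by at most $1-1/(4d)$. After $O(\log L)$
rounds, at most $N/L^2$ edges of $H$ join different clusters. Let $B_1$ be the
set of their endpoints and put $B:=B_0\cup B_1$. Then $|B|=O(N/L^2)$.

To implement a round, each center finds its leaves by filtering its adjacency
array. The arrays of merged clusters are concatenated, all entries are
relabeled, and each array is sorted to combine parallel edges. Each array has
length $2^{O(\log^2L)}$, because clustered vertices have degree at most $L^2$.
The total length sorted and the remaining work are linear in the size of $J$,
which decreases geometrically. At the end, traversing the rounds in reverse and
assigning each cluster a range of positions lists the members of the final
clusters, and of $B_0$, in $O(N)$ work.

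\emph{Grouping clusters.} For each final cluster $K$, compute by sorting its set
$\Gamma(K)$ of neighbors in $B_0$. We partition the clusters into groups of at
most $L^2$ clusters with a common set $\Gamma$. The union of a group, with $B_1$
removed, becomes a cell, and it has size $2^{O(\log^2L)}$. Its neighbors lie in
$\Gamma$ or are vertices of $B_1$ inside the group. It therefore suffices to make
$|\Gamma|$ sum to $O(N/L)$ over the groups.

Every cluster with $\Gamma(K)=\emptyset$ or $|\Gamma(K)|>2d$ forms its own group.
Suppose that there are $k$ clusters of the second kind and that their sets have
total size $e$. Together with $B_0$ they form a bipartite minor of $H$ with $e$
edges. Hence $e\le d(k+|B_0|)\le e/2+d|B_0|$, and $e=O(N/L^2)$.

Call the other clusters \emph{thin}. Each thin cluster marks one edge to each of
its neighbors in $B_0$, and each $u\in B_0$ filters its adjacency array to list
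its adjacent thin clusters. These lists have total length at most $2dN$. Cut them
into $O(N/L^2)$ blocks of at most $L^2$ entries, and sort each block into
\emph{classes} of clusters with equal $\Gamma$. A class is \emph{large} if it has
at least $L$ members. Every cluster that belongs to a large class chooses one,
and the clusters choosing the same class form a group. This gives at most $2dN/L$
groups. Every remaining thin cluster forms its own group.

To count the remaining clusters, put $b:=d+2^d$. By Lemma~\ref{lem:nbhd}, any $k$
distinct nonempty sets $\Gamma(K)$ have a union of size at least $k/b$. By Hall's
theorem, each such set can be assigned to one of its elements so that no vertex
receives more than $b$ sets. This assignment is used only in the analysis. A
remaining cluster $K$ lies in a small class in the list of the vertex to which
$\Gamma(K)$ is assigned. Each block contains at most $b$ classes of this kind, so
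at most $bL\cdot O(N/L^2)=O(N/L)$ clusters remain. Every group of thin clusters
has $|\Gamma|\le2d$, which completes the proof.
\end{proof}

\subsection{Refining cells}
The next lemma is the recursion of Frederickson \cite{Fre87}, with costs.

\begin{lemma}\label{lem:refine}
There is a constant $a\ge1$ with the following property. Suppose that all masses
are at most $r$, and that we are given a division of total cost $O(M/\sqrt r)$
whose cells have size at most $s$, where $s\ge2$. Then a division of scale $r$ can
be computed in $O(N\log^as)$ work and $\poly(\log n)$ depth. Each given cell $C$
is processed separately, using only $r$ and $H\langle C\rangle$ with its costs and
masses.
\end{lemma}
\begin{proof}
Put $\sigma:=\lceil\sqrt r\,\rceil$ and $\load(C):=m(C)+\sigma c(\partial C)$. The
given cells have total load $O(M)$.

To split a cell $C$ of load $\lambda$, apply Theorem~\ref{thm:costs} to
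$H\langle C\rangle$, with weights $\mu=m$ on $C$ and $\mu=\sigma c$ on
$\partial C$. The total weight is $\lambda$. Since $c^2\le\mu$, the separator $S$
satisfies $c(S)\le\kappa\sqrt\lambda$ for a constant $\kappa\ge1$. Group the
remaining components into two sides $X_1,X_2$ of weight at most $2\lambda/3$
each. For this, let $X_1$ be a component of weight at least $\lambda/3$ if there
is one, and otherwise a longest prefix of the components of weight at most
$2\lambda/3$. Add $S\cap C$ to the boundary and replace $C$ by the cells
$C_i:=C\cap X_i$.

We have $\partial C_i\subseteq(X_i\cap\partial C)\cup S$, and thus
$\load(C_i)\le\mu(X_i)+\kappa\sigma\sqrt\lambda$. For
$\lambda\ge(12\kappa\sigma)^2$, it follows that
\[
  \load(C_i)\le\tfrac34\lambda,
  \qquad
  \load(C_1)+\load(C_2)\le\big(1+2\kappa\sigma/\sqrt\lambda\big)\lambda .
\]

Consider a given cell of load $\lambda_0$, and put $\lambda_j:=(3/4)^j\lambda_0$.
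In phase $j=1,2,\dots$, as long as $\lambda_j\ge(12\kappa\sigma)^2$, split all of
its current subcells whose load exceeds $\lambda_j$. After phase $j$ all their
loads are at most $\lambda_j$, so the final loads are $O(r)$. Phase $j$
multiplies their total load by at most $1+2\kappa\sigma/\sqrt{\lambda_j}$. The
geometric sum $\sum_j\sigma/\sqrt{\lambda_j}$ is $O(1)$, so the total load stays
$O(\lambda_0)$. The separators of phase $j$ therefore cost
$O(\lambda_0/\sqrt{\lambda_j})$, and those of all phases cost
$O(\lambda_0/\sigma)$. Summing over the given cells shows that the result has
scale $r$.

Finally, $\lambda_0=O(sr)$, so there are $O(\log s)$ phases. Each applies
Theorem~\ref{thm:costs} to graphs of size at most $s$ and total size $O(N)$.
\end{proof}

\subsection{Contracting cells}
The last lemma turns a division into a smaller instance whose total mass is
larger by at most a constant factor.

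\begin{lemma}\label{lem:contract}
Suppose that $r\le\poly(\log n)$ and that all masses of $H$ are at most
$\sqrt r$. From a division of scale $r$ one can compute an instance $H'$ with
$O(M/\sqrt r)$ vertices, individual masses $O(r)$, and total mass $O(M)$. For any
$r'\ge r$, a division of $H'$ of scale $r'$ can be lifted to a division of $H$ of
scale $r'$. Both steps take $O(N)$ work and $\poly(\log n)$ depth.
\end{lemma}
\begin{proof}
Consider the components of $H[C]$ for each cell $C$, and set aside those with no
neighbor in $B$. A \emph{bundle} $x$ is the union of all components in one cell
that have a given nonempty neighborhood $\partial x\subseteq B$. The graph $H'$
consists of $H[B]$ and one vertex for each bundle $x$, adjacent to $\partial x$.
It is a minor of $H$, obtained by contracting one component of each bundle and
deleting all other components. By Lemma~\ref{lem:nbhd}, a cell $C$ contains
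$O(|\partial C|)$ bundles. Hence $H'$ has $O(M/\sqrt r)$ vertices.

The vertices of $B$ keep their costs and masses. A bundle receives
\[
  c'(x):=c(\partial x)=O(\sqrt r),\qquad m'(x):=m(x)+c'(x)^2=O(r).
\]
To bound the total mass, orient $H'$ with out-degrees at most $d$, and let $I(x)$
be the set of in-neighbors of a bundle $x$. All costs in $H$ are at most
$r^{1/4}$, so $c'(x)\le dr^{1/4}+c(I(x))$. Moreover $c(I(x))=O(\sqrt r)$ and
$\sum_xc(I(x))\le d\,c(B)$. Therefore
\[
  \sum_xc'(x)^2\le 2d^2\sqrt r\,|V(H')|+O(\sqrt r)\,c(B)=O(M).
\]

Every cell has size $O(r)\le\poly(\log n)$. One processor can thus give its
vertices and neighbors local names by sorting, find its components, and group
their neighborhoods by radix sort, all in time linear in the size of the cell. It
then marks one edge of $H$ for each pair $x$ and $u\in\partial x$. The vertices of
$B$ obtain their new adjacency arrays by filtering.

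Now let a division of $H'$ of scale $r'$ be given, with boundary $B'$. Put
$\Lambda(u):=\{u\}$ for $u\in B$ and $\Lambda(x):=\partial x$ for a bundle $x$,
and extend $\Lambda$ to sets by taking unions. Then $c(\Lambda(Y))\le c'(Y)$ for
all $Y$. The lifted division has boundary $B^*:=\Lambda(B')$ and three kinds of
cells:
\begin{enumerate}[label=(\roman*)]
\item each component that was set aside;
\item each bundle that belongs to $B'$;
\item for each cell $C'$ of $H'$, the set $C^*$ of vertices of $H$ that are
represented by a vertex of $C'$ and are not in $B^*$.
\end{enumerate}
These sets partition $V(H)\setminus B^*$ and have mass $O(r')$. A cell of the
first kind has no neighbors. A cell $x$ of the second kind has neighborhood
$\Lambda(x)\subseteq B^*$, of cost $O(\sqrt r)$.

For the third kind we claim that $\partial C^*\subseteq\Lambda(\partial C')$. Let
$v\in C^*$ have a neighbor $u\notin C^*$. Suppose first that $u$ is represented in
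$C'$. Then $u\in B^*\setminus B'$, so $u\in\partial x$ for a bundle $x\in B'$, and
this bundle lies in $\partial C'$. Suppose next that $u$ is represented outside
$C'$, and hence in $\partial C'$. Its representative cannot be a bundle $x$, since
then $v\in\partial x\subseteq B^*$. So $u$ represents itself and lies in
$\partial C'$. This proves the claim.

Consequently there are no edges between different lifted cells, and
$c(\partial C^*)\le c'(\partial C')=O(\sqrt{r'})$. The total cost is at most
$2c'(B')+\sum_{C'}c'(\partial C')=O(M/\sqrt{r'})$. Each vertex of $B$ decides
whether it lies in $B^*$ by inspecting itself and its neighbors in $H'$, and the
cells are assembled by prefix sums and filtering.
\end{proof}

\section{Separators and $r$-divisions in linear work}\label{sec:linear}

We now combine the three lemmas. The first two give three ways to compute a
division, with different overheads.

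\begin{lemma}\label{lem:regimes}
Let $2\le r\le n$, and let an instance have $N=O(n)$ vertices and masses at most
$r$. A division of scale $r$ can be computed in $\poly(\log n)$ depth and
\begin{enumerate}[label=(\Alph*)]
\item\label{A} $O(N\log^an)$ work;
\item\label{B} $O(N\log^{2a}r)$ work;
\item\label{C} $O(n)$ work, provided that $c=m=1$ and $r\le\poly(\log\log n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For \ref{A}, apply Lemma~\ref{lem:refine} to the division with empty boundary and
a single cell.

For \ref{B}, first apply Lemma~\ref{lem:crude} with $L=r$. Costs are at most
$\sqrt r$ and $N\le M$, so the resulting division has total cost $O(M/\sqrt r)$.
Then apply Lemma~\ref{lem:refine}. Since $\log s=O(\log^2r)$, sorting and
refinement together take $O(N\log^{2a}r)$ work.

For \ref{C}, use the same two steps. Now
$s=2^{O((\log\log\log n)^2)}=(\log n)^{o(1)}$, so each list in
Lemma~\ref{lem:crude} is sorted by one processor in linear time. For each
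resulting cell $C$, one processor gives local names to the vertices of
$H\langle C\rangle$, with those of $C$ first. It encodes $|C|$ and the edge list
in $O(s\log s)=o(\log n)$ bits, in time linear in the size of $C$. There are only
$n^{o(1)}$ codes. We run Lemma~\ref{lem:refine} on all of them in parallel,
abandoning any run that exceeds the time bound for valid inputs, and store the
answers in a table. This takes $n^{o(1)}$ work. Each cell then reads its
refinement from the table in $O(|C|)$ time.
\end{proof}

\begin{theorem}\label{thm:main}
For every $1\le r\le n$, a division of $G$ of scale $r$, with $c=m=1$, can be
computed in $O(n)$ work and $\poly(\log n)$ depth.
\end{theorem}
\begin{proof}
If $r=1$ or $n$ is bounded by a constant, put every vertex in the boundary.
Otherwise set
\[
  r_1:=\lceil(\log\log n)^{4a}\rceil,\qquad r_2:=\lceil(\log n)^{2a}\rceil .
\]
Compute a division of $G$ of scale $r_1$ by \ref{C}, and contract it by
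Lemma~\ref{lem:contract}. The resulting instance $H_1$ has
$O(n/(\log\log n)^{2a})$ vertices, total mass $O(n)$, and individual masses
$O(r_1)$. For large $n$, these masses are at most $\sqrt{r_2}$.

Next compute a division of $H_1$ of scale $r_2$ by \ref{B}. This takes $O(n)$
work, because $\log r_2=O(\log\log n)$. Contracting it gives an instance $H_2$
with $O(n/\log^an)$ vertices, total mass $O(n)$, and individual masses $O(r_2)$.

Let $\kappa\ge1$ be a constant such that the masses of $H_i$ are at most
$\kappa r_i$ for $i=1,2$. If $r<\kappa r_1$, apply \ref{C} to $G$. If
$\kappa r_1\le r<\kappa r_2$, apply \ref{B} to $H_1$ and lift the result once. If
$r\ge\kappa r_2$, apply \ref{A} to $H_2$ and lift the result twice. In each case
there are constantly many steps, each taking $O(n)$ work and $\poly(\log n)$
depth.
\end{proof}

\begin{corollary}\label{cor:separator}
Given nonnegative integer vertex weights at most $\poly(n)$ on $G$, one can find,
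in $O(n)$ work and $\poly(\log n)$ depth, a set of $O(\sqrt n)$ vertices whose
removal leaves no component with more than half of the total weight.
\end{corollary}
\begin{proof}
Let $W$ be the total weight. If the graph has constant size, remove all its
vertices. Otherwise apply Theorem~\ref{thm:main} with $r$ a sufficiently small
constant fraction of $n$. The boundary has $O(\sqrt n)$ vertices and every cell
has at most $n/2$. Remove the boundary. At most one cell has weight greater than
$W/2$. If there is one, repeat on the subgraph that it induces, keeping the
threshold $W/2$. The number of vertices at least halves each time, so the work is
$\sum_iO(n/2^i)=O(n)$, and $\sum_iO(\sqrt{n/2^i})=O(\sqrt n)$ vertices are
removed.
\end{proof}

\begin{corollary}\label{cor:regions}
For every $1\le r\le n$, an $r$-division of $G$ can be computed in $O(n)$ work and
$\poly(\log n)$ depth.
\end{corollary}
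\begin{proof}
Take the division of Theorem~\ref{thm:main} and put
$\sigma:=\lceil\sqrt r\,\rceil$. Partition the edges into pieces as follows. The
edges incident to a cell $C$ form one piece, of load $|C|+\sigma|\partial C|$.
Each of the at most $d|B|$ edges inside $B$ forms a piece of load $2\sigma$. Every
load is $O(r)$, and the loads sum to $O(n)$. List the pieces and cut the list
whenever the prefix sum of the loads passes a multiple of $r$. This gives $O(n/r)$
regions, each of load $O(r)$ and hence with $O(r)$ vertices. Only vertices of $B$
can be shared between regions, and each such vertex of a region contributes at
least $\sigma$ to its load. Every region therefore has $O(\sqrt r)$ shared
vertices.
\end{proof}

\end{document}
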